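\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fo}{\mathfrak o}
\newcommand{\sA}{\mathsf A}
\newcommand{\sR}{\mathsf R}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sH}{\mathsf H}
\newcommand{\sk}{\mathsf k}
\newcommand{\tD}{\widetilde D}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\gr}{\operatorname{gr}}
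\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The spectrum of $c_1$ for spherical varieties]{Superpotentials for spherical Fano varieties and the full spectrum of the first Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a smooth spherical Fano variety $X$ we attach finitely many explicit superpotentials, indexed by certain parabolic subgroups. For general equivariant and quantum parameters, we prove that their critical values are exactly the eigenvalues of quantum multiplication by $c_1(X)$, with explicit multiplicities. Letting the equivariant parameters tend to zero gives the whole non-equivariant spectrum, for every value of the quantum parameters. The main step is a classification of all irreducible components of the equivariant quantum cohomology of $X$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

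A mirror of a Fano manifold $X$ is a family of varieties over the torus $Q$ of quantum parameters, carrying a function whose critical points describe the small quantum cohomology of $X$. For toric manifolds this function is Givental's Laurent polynomial. For a flag variety $G/P$ it is Rietsch's superpotential $f_P$ \cite{Ri}, defined on a subvariety $\mathcal X_P$ of the Langlands dual group. In type $A$, Li, Rietsch, Yang and Zhang \cite{LRYZ} wrote $f_P$ in Pl\"ucker coordinates and proved that its class in the Jacobi ring is the first Chern class. This established the following folklore conjecture for those varieties.

\begin{conjecture}\label{conj}
The spectrum of quantum multiplication by $c_1(X)$ is the set of critical values of the mirror superpotential.
\end{conjecture}

The toric case is due to Auroux, Kontsevich and Seidel \cite{Au}. Chow \cite{Ch1,Ch2} treated every $G/P$, with equivariant parameters. His mirror theorem was extended to big quantum cohomology in \cite{HLYZZ}, and Schubert varieties are studied in \cite{LRY}.

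Toric varieties and flag varieties are both \emph{spherical}: a reductive group $G$ acts, and a Borel subgroup $B$ has an open orbit. Horospherical varieties, complete quadrics, and equivariant compactifications of reductive groups and symmetric spaces are also spherical. Their quantum cohomology has been computed in special cases, see for instance \cite{GPPS}. In this paper we determine the whole spectrum of $c_1(X)$ for every smooth spherical Fano variety $X$.

In this generality several superpotentials are needed. Let $T\subset B$ be a maximal torus, let $P=LU\supset B$ be a parabolic subgroup, and put $T_L=T\cap[L,L]$. For a subgroup $T_L\subset H\subset L$, let $W_H$ be the image of $N_H(T_L)$ in the Weyl group $W_L$.

\begin{defn}\label{d:adm}
The parabolic subgroup $P$ is \emph{admissible} if its open orbit in $X$ has a point whose stabilizer $H$ is reductive, satisfies $T_L\subset H\subset L$, and has the following properties.
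\begin{enumerate}
\item[(A1)] $W_H$ fixes no nonzero vector of $\operatorname{Lie}T_L$.
\item[(A2)] If a reflection $s_\alpha$ lies in $W_H$, then $\alpha$ is a root of $H$.
\item[(A3)] The half sum $\rho_H$ of the positive roots of $H$ is integral on the coroots of $L$.
\end{enumerate}
We then put $r_P=[W_L:W_H]$.
\end{defn}

The stabilizer $P(X)$ of the open $B$-orbit is always admissible, with $r_{P(X)}=1$. In Section~\ref{s:W} we attach to each admissible $P$ a smooth affine family $\check X_P\to Q$, with a superpotential
\[
\F_P=f_P+\sum_D n_Dz_D .
\]
Here $D$ runs over the $P$-stable prime divisors of $X$, the $z_D$ are torus coordinates, and each $n_D$ is zero or the index of a stabilizer in $H$. The quantum parameters of $G/P$ and of $X$ are signed monomials in the $z_D$. There is also an equivariant version $\widetilde\F_P$, which differs from $\F_P$ by logarithmic terms linear in $a\in\ft=\operatorname{Lie}T$. Let $\sJ_P$ be its fiberwise Jacobi ring, an algebra over $\sA=\C[\ft\times Q]$.

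\begin{thm}\label{t:B}
For every admissible $P$, the ring $\sJ_P$ is a domain, and the map $\operatorname{Spec}\sJ_P\to\ft\times Q$ is \'etale at some point with $a=0$.
\end{thm}

\begin{example}\label{ex}
(1) Let $X$ be the four-dimensional quadric and $G=\mathrm{Spin}_5$. There are two admissible subgroups. For $P=P(X)$, the variety $G/P$ is the three-dimensional quadric, with quantum parameter $t$, and $\F_P=f_P+q/t$. The critical values of $f_P$ are $0$ and $3(4t)^{1/3}$, so those of $\F_P$ are the four numbers $4(4q)^{1/4}$. For $P=G$ we get the zero function on a point, with $r_G=2$. These are the six eigenvalues of $c_1(X)$.

(2) For $X=\PP(\mathfrak{sl}_2)$ and $G=SL_2$, only $B$ is admissible. We have $\F_B=x+z^2/x+2z+y$ with $zy^2=q$, and the critical values are $3q^{1/3}$.

(3) Let $X$ be any smooth Fano equivariant compactification of $G_2/SO_4$, of $F_4/\mathrm{Spin}_9$, or of $E_8/D_8$. Then $G$ is admissible and $\F_G$ is the zero function on a point. The multiplicity $r_G$ is $3$, $3$ or $135$.
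\end{example}

On the A-side, let $\sR=QH_T^*(X)[q^{-1}]$, and let $\sR^{\rm div}$ be the $\sA$-subalgebra generated by $H^2_T(X)$. Our main result is the following.

\begin{thm}\label{t:main}
Let $X$ be a smooth spherical Fano variety. There is an injective homomorphism of $\sA$-algebras
\[
\Theta:\sR^{\rm div}\longrightarrow\prod_{P\ \mathrm{admissible}}\sJ_P
\qqu\text{with}\qquad\Theta(c_1^T(X))=([\F_P])_P .
\]
Over the fraction field of $\sA$ it becomes an isomorphism, and $\sR$ has rank $r_P$ over the factor indexed by $P$.
\end{thm}

\begin{cor}\label{c:main}
For general $(a,q)$ we have
\begin{equation}\label{e:char}
\det\big(u-c_1^T(X)\star\big)=\prod_{P\ \mathrm{admissible}}\ \prod_y\big(u-\F_P(y)\big)^{r_P},
\end{equation}
where $y$ runs over the critical points of $\widetilde\F_P$ over $(a,q)$. For every $q_0\in Q$, the characteristic polynomial of $c_1(X)\star$ on $QH^*(X)_{q_0}$ is the limit of the right-hand side as $(a,q)\to(0,q_0)$. Every critical value of an $\F_P$ on the fiber over $q_0$ is a root of this polynomial.
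\end{cor}

For toric and flag varieties, $P(X)$ is the only admissible subgroup and $\F_{P(X)}$ is the usual superpotential. The flag case is an input to our proof.

\begin{remark}\label{r:limit}
The limit cannot be omitted, because critical points may leave $\check X_P$ as $a\to0$. For the three-dimensional quadric under $SL_2\times SL_2$, the only superpotential is $x+z/x+y+z/y+q/z$. It has four critical points for general $a$, and three for $a=0$. So the corollary gives the equivariant form of Conjecture~\ref{conj} for general parameters, and it gives the non-equivariant form once such limiting critical values are counted. Chen and Kalashnikov \cite{CK} recover the missing critical points of the Eguchi--Hori--Xiong mirror of a Grassmannian in the same spirit.
\end{remark}

The harder half of Theorem~\ref{t:main} is that no eigenvalue is missed. It rests on the following result, which we prove at the same time.

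\begin{thm}\label{t:comp}
The irreducible components of $\operatorname{Spec}QH_G^*(X)[q^{-1}]$ are in bijection with the admissible parabolic subgroups.
\end{thm}

An admissible $P$ gives a homogeneous monotone Lagrangian in $X\times G/P$, and its Floer cohomology produces a component. We count its discs by extending the method of Evans--Lekili \cite{EL} and Smith \cite{Sm}. The idea of comparing a $G$-variety with flag varieties through their Seidel elements is Teleman's \cite{Te}. Conversely, a component determines a set of $T$-fixed points, and we show that an extremal one determines an admissible $P$. Both constructions are injective, which forces them to be bijective.

\subsection*{Remarks for further directions}
We do not construct a partial compactification of the varieties $\check X_P$ that contains the limiting points of Remark~\ref{r:limit}. One is needed to present $QH^*(X)$ itself as a Jacobi ring. It would also be interesting to lift Theorem~\ref{t:main} to quantum $D$-modules.

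Section~\ref{s:pre} collects background, and Section~\ref{s:W} constructs the superpotentials. In Section~\ref{s:QH} we deduce the main theorems from Propositions~\ref{p:floer} and~\ref{p:comp}, which are proved in Sections~\ref{s:floer} and~\ref{s:comp}. The Appendix settles a question of signs.

\section{Preliminaries}\label{s:pre}

\subsection{Notation}
After passing to a finite cover, $G=G'\times Z$, with $G'$ semisimple and simply connected and $Z$ a torus. We write $a=a'+a''$ for the corresponding decomposition of $a\in\ft$. Let $W$ be the Weyl group. For $P=LU\supset B$, let $I_P$ be the set of simple roots of $L$, let $I^P$ be its complement, and let $2\rho_P$ be the sum of the roots of $U$. For a character $\omega$ of $P$ put $\LL_\omega=G\times^P\C_{-\omega}$. Cohomology has complex coefficients, and $H_T^*(\mathrm{pt})=\C[\ft]$.

Fix a basis $\mathcal A_i$ of $\operatorname{Pic}X$ consisting of ample line bundles, and linearize each of them. This linearizes all line bundles on $X$. For $d\in H_2(X,\Z)$ put $q^d=\prod q_i^{\mathcal A_i\cdot d}$, and let $Q=\operatorname{Spec}\C[q_i^{\pm1}]$. The class $c_1^T(X)$ always refers to the natural action on $TX$.

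\subsection{Spherical varieties}
For a $B$-stable prime divisor $D$, let $\omega_D$ be the weight of the canonical section of $\mathcal O(D)$. Let $\Lambda$ be the lattice of weights of rational $B$-eigenfunctions, and let $v_D(\chi)$ be the order along $D$ of the eigenfunction of weight $\chi$. Then $\chi=\sum v_D(\chi)\omega_D$.

We use the local structure theorem \cite{BLV,Kn}, combined with Luna's description of smooth affine varieties without invariants \cite{Lu}.

\begin{thm}\label{t:LST}
{\rm(1)} In any spherical variety, let $P=LU$ be the stabilizer of the open $B$-orbit. Some point of this orbit has a stabilizer in $P$ lying between $[L,L]$ and $L$.

{\rm(2)} Let $\sigma$ be a $B$-eigensection of an ample line bundle on $X$, and let $I_P$ be the set of simple roots orthogonal to its weight. Then $\{\sigma\neq0\}\cong P\times^{H'}V$ for a reductive subgroup $H'\subset L$ and an $H'$-module $V$.
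\end{thm}

\begin{thm}[Brion {\cite[Section 7]{Br}}]\label{t:brion}
Each component of the fixed locus of a subtorus of $T$ in a spherical variety is spherical under the centralizer of that subtorus. In particular $X^T$ is finite. For a subtorus $(\ker w)^\circ$ of codimension one, each component in $X$ is a point, a projective line or a surface. In the last case $w$ is proportional to a root $\alpha$. As a variety under the corresponding $SL_2$, the surface is then a projective plane with nontrivial action, or $\PP^1\times\PP^1$ with the diagonal action, or the ruled surface $\mathbb F_n$ with $n\ge1$ and its natural action.
\end{thm}

\subsection{The mirror of a flag variety}
Let $\check G$ be the Langlands dual of $G'$, with its usual subgroups $\check T$, $\check B_-$, $\check U$ and $\check L$. Let $e^*$ be the sum of the simple root coordinates on $\check U$, also viewed as an element of $\check\fg^*$. In the conventions of \cite{Ch2},
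\[
\mathcal X_P=\check B_-\cap\check U\,Z(\check L)\,\bar w_P\,\check U,\qquad f_P(u_1t\bar w_Pu_2)=e^*(u_1)+e^*(u_2),
\]
where $w_P$ is the product of the longest elements of $W_L$ and $W$. The functions $t_\alpha=\alpha^\vee(t)$, for $\alpha\in I^P$, are coordinates on $Z(\check L)$. Let $p:\check B_-\to\check T$ be the projection.

\begin{thm}[Rietsch \cite{Ri}, Chow \cite{Ch1,Ch2}]\label{t:chow}
Put $\tilde f=f_P-\pair a{\log p}$, where only $a'$ contributes to the pairing. The Jacobi ring of $\tilde f$ along the fibers of $t$ is isomorphic to $QH^*_T(G/P)[t^{-1}]$, with the $t_\alpha$ as quantum parameters. Under this isomorphism $t_\alpha\partial_{t_\alpha}\tilde f=c_1^T(\LL_{\omega_\alpha})$ and $f_P=c_1^T(G/P)$. Every critical point $b\in\check B_-$ fixes $e^*+a'$ under the coadjoint action.
\end{thm}

By the last statement, $b$ is determined by $a$ and $p(b)$ when $a$ is regular, and $p(b)=1$ when $a=0$. The variety $\mathcal X_P$ is graded, with $\deg f_P=1$, $\deg p=0$ and $\deg t_\alpha=\pair{2\rho_P}{\alpha^\vee}$.

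\section{The superpotentials}\label{s:W}

Throughout this section $P$ is admissible.

\subsection{The boundary of the open orbit}
The open $P$-orbit $X_P\cong P/H$ is affine. Its complement is therefore the union of the set $\D_P$ of $P$-stable prime divisors. By (A1), the group $\operatorname{Pic}X_P$ of characters of $H$ modulo those of $P$ is finite, so $\D_P$ spans $\operatorname{Pic}X\otimes\mathbb Q$. The relations are the divisors $\sum v_D(\chi)D$, where $\chi$ lies in the lattice $\Lambda_P$ of characters of $P$ that are trivial on $H$.

Put $Y=X\times G/P$ and $n=\dim Y$. The open $G$-orbit $Y^\circ\cong G/H$ is the complement of the divisors $\tD=G\cdot(D\times\{eP\})$, and
\[
[\tD]=c_1^T(\mathcal O(D))+c_1^T(\LL_{\omega_D}).
\]
Give $\fg$ the trace form of a faithful representation. This form is nondegenerate on the Lie algebra of an algebraic subgroup exactly when the subgroup is reductive. View an orthonormal basis $(\xi_i)$ as vector fields on $Y$, and put
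\[
s=\sum_{i_1<\dots<i_n}(\xi_{i_1}\wedge\dots\wedge\xi_{i_n})^{\otimes2}\in H^0(Y,K_Y^{-2})^G .
\]
By the Cauchy--Binet formula, $s(y)\neq0$ if and only if $\fg\to T_yY$ is onto with reductive kernel. So we can write $\operatorname{div}s=2\sum m_D\tD$ with $m_D\in\frac12\Z$, and then
\begin{equation}\label{e:c1}
\sum m_D[\tD]=c_1^T(X)+c_1^T(G/P).
\end{equation}

\begin{lemma}\label{l:nu}
We have $m_D\ge1$. Suppose that $m_D=1$, and let $\nu$ be a nonzero normal vector to $D$ at a general point $x$. Then $\fg$ spans $TY(-\log\tD)$ at $(x,eP)$, and the stabilizer $P_\nu$ is conjugate in $P$ to a subgroup of finite index in $H$. Moreover, $\nu$ is the normal vector at $\zeta=0$ of a curve $\zeta\mapsto\zeta^\xi x_1$ that is fixed pointwise by $P_\nu$. Here $x_1\in X_P$, and $\xi$ is a rational cocharacter centralizing $P_\nu$, with $e^{2\pi i\xi}\in P_\nu$.
\end{lemma}

\begin{proof}
The $\xi_i$ are sections of $TY(-\log\tD)$. Hence $m_D\ge1$, with equality if and only if they span this bundle at $(x,eP)$ with reductive kernel. In that case $G\nu$ is open in the normal bundle, and $G_\nu=P_\nu$ is reductive of dimension $\dim H$. The group $P_x$ is an extension of $\C^*$ by $P_\nu$, so it is reductive too.

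Linearizing a maximal compact subgroup of $P_x$ near $x$ gives an invariant germ of a curve transverse to $D$. This germ is fixed pointwise by $P_\nu$. It is parametrized by a central rational cocharacter $\xi$ of $P_x$ of weight one on the normal line.
\end{proof}

We put $n_D=[H:P_\nu]$ if $m_D=1$, and $n_D=0$ if $m_D>1$. Thus $m_Dn_D=n_D$.

\subsection{The superpotential $\F_P$}
Let $\kappa=2\rho_L-2\rho_H$ be the sum of the positive roots of $L$ that are not roots of $H$. By (A3), its class modulo $2$ is $W_L$-invariant, so this class does not depend on the choice of $H$. Take variables $z_D$ for $D\in\D_P$, and set
\begin{equation}\label{e:mon}
q^d=\prod_Dz_D^{D\cdot d},\qquad t_\alpha=(-1)^{\pair\kappa{\alpha^\vee}}\prod_Dz_D^{\pair{\omega_D}{\alpha^\vee}}\quad(\alpha\in I^P).
\end{equation}
Let $\Gamma_P\subset\Z^{\D_P}$ be generated by the exponents of these monomials and of the $z_D$ with $m_D=1$. By Lemma~\ref{l:proper} below it has finite index. Put $\sk=\C[\Gamma_P]$ and $\mathcal Z_P=\operatorname{Spec}\sk$.

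\begin{defn}
Let $\check X_P=\mathcal X_P\times_{Z(\check L)}\mathcal Z_P$, mapped to $Q$ by \eqref{e:mon}. We define
\[
\F_P=f_P+\sum_Dn_Dz_D,\qquad\widetilde\F_P=\F_P+\pair a{\log p}+\sum_D\omega_D(a'')\log z_D .
\]
The ring $\sJ_P$ is the quotient of $\C[\ft\times\check X_P]$ by the derivatives of $\widetilde\F_P$ along the fibers of $\check X_P\to Q$.
\end{defn}

The fibers have dimension $\dim G/P+\operatorname{rk}\Lambda_P$, which equals $\dim X$ when $P=P(X)$. Setting $\deg z_D=m_D$ and $\deg a=1$ makes $\sJ_P$ a graded ring, by \eqref{e:c1}.

Let $QH^*_T(G/P)\otimes\sk$ denote the base change in which the quantum parameter indexed by $\alpha$ is sent to
\begin{equation}\label{e:twist}
(-1)^{\pair{2\rho_P}{\alpha^\vee}}t_\alpha=(-1)^{\pair{2\rho_H}{\alpha^\vee}}\prod_Dz_D^{\pair{\omega_D}{\alpha^\vee}} .
\end{equation}
Compose the isomorphism of Theorem~\ref{t:chow} with multiplication by $(-1)^k$ on $H_T^{2k}(G/P)$. This identifies the base change with the Jacobi ring of $\widetilde\F_P$ along the fibers of $\check X_P\to\mathcal Z_P$, and gives
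\begin{equation}\label{e:der}
z_D\partial_{z_D}\widetilde\F_P=n_Dz_D-c_1^T(\LL_{\omega_D}),\qquad f_P=-c_1^T(G/P).
\end{equation}
Consequently
\begin{equation}\label{e:J}
\sJ_P=\big(QH_T^*(G/P)\otimes\sk\big)\Big/\Big(c_1^T(\LL_\chi)-\sum_Dv_D(\chi)n_Dz_D\ :\ \chi\in\Lambda_P\Big).
\end{equation}
Filter this ring by cohomological degree, with $\sk$ in degree zero. For $\chi$ in a basis of $\Lambda_P$, the classes $c_1^T(\LL_\chi)$ form a regular sequence. Hence, with $\ft_H=\ft\cap\operatorname{Lie}H$,
\begin{equation}\label{e:gr}
\sJ_P=\C[\ft]\otimes_{\C[\ft]^W}\sJ_P^W,\qquad\gr\sJ_P^W=\sk\otimes\C[\ft_H]^{W_L}.
\end{equation}

\subsection{A nondegenerate critical point}

\begin{lemma}\label{l:proper}
If $\chi\in\Lambda_P$ is dominant and nonzero, then $v_D(\chi)<0$ for some $D$ with $m_D=1$.
\end{lemma}

\begin{proof}
Let $c>0$ be maximal such that $E=\sum(m_D+c\,v_D(\chi))D$ is effective. Some $D$ with $v_D(\chi)<0$ does not occur in $E$, and we show that $m_D=1$.

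The divisor $E$ is ample, and its weight agrees with $2\rho_P+c\chi$ on coroots. So $X\setminus E\cong P\times^{H'}V$ with $H'\subset L$. We may assume that $H$ is the stabilizer of a vector $v\in V$ with open orbit.

Let $T'=(T\cap H')^\circ$. The orbit $T'v$ is open in $V^{T_L}$, as one sees by taking $T_L$-invariants in $V=\operatorname{Lie}H'/\operatorname{Lie}H$. For a root $\alpha$ of $H'$, a representative of $s_\alpha$ in $H'$ preserves this orbit, so it lies in $T'H$. By (A2), $\alpha$ is a root of $H$. Therefore $V=V^{T_L}$, and $V$ is a toric variety under $T'$. The divisor $D$ comes from a coordinate hyperplane, along which the invariant volume form has a simple pole.
\end{proof}

The next lemma is proved in the Appendix.

\begin{lemma}\label{l:sign}
Some point of $\mathcal Z_P$ has $t_\alpha=1$ for all $\alpha\in I^P$, and $z_D=1$ whenever $m_D=1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:B}]
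Suppose that all $t_\alpha$ are positive. The matrix $A(t)$ of $c_1(G/P)\star$ in the Schubert basis is then nonnegative and irreducible \cite{ChLi}. Its spectral radius $E(t)$ is thus a simple eigenvalue, and so it is the value of $f_P$ at a nondegenerate critical point.

Let $m=\deg t_\alpha$. The coefficient of $t_\alpha\cdot1$ in $c_1^{\star m}$ is at least $m\langle c_1^{m-1},\mathrm{pt}\rangle_{\alpha^\vee}$. This is positive, because the curves of class $\alpha^\vee$ through a point sweep out a variety of dimension $m-1$. Hence $E(t)^m\ge c\,t_\alpha$ for a constant $c>0$.

Translate the point of Lemma~\ref{l:sign} by $\Lambda_P\otimes\mathbb R_{>0}$. By Lemma~\ref{l:proper}, the function $E+\sum n_Dz_D$ is proper on the resulting set, so it has a minimum. We claim that its second derivative along every one-parameter subgroup is positive.

Along such a subgroup, the entries of $A$ are positive combinations of exponentials $e^{k\tau}$. Conjugating by a diagonal matrix of exponentials, we can arrange that the positive eigenvector $v$ has $v'(0)=0$. If $\ell$ is the positive left eigenvector, then $E''(0)=\ell A''(0)v/\ell v\ge0$. Equality forces every exponent $k$ to vanish, so that $E$ is constant. The same alternative holds for each $n_Dz_D$, and properness proves the claim.

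The minimum is therefore a nondegenerate critical point of $\F_P$. This is the required point with $a=0$. By \eqref{e:gr}, $\sJ_P$ is free over the domain $\sJ_P^W$, and $W$ permutes its irreducible components transitively. Our point is smooth and fixed by $W$. So there is only one component, and it is reduced.
\end{proof}

\section{Quantum cohomology of spherical varieties}\label{s:QH}

\subsection{Fixed points and Seidel elements}
Since $X^T$ is finite, Hensel's lemma lifts restriction to $x\in X^T$ to a character
\[
\ev_x:QH_T^*(X)\longrightarrow\C(\ft)[[q]].
\]
So $\sR$ is generically semisimple, and its irreducible components partition $X^T$. Call a subset of $X^T$ a \emph{block} if it corresponds to a $W$-orbit of components. Blocks are in bijection with the irreducible components of $\sR^W=QH_G^*(X)[q^{-1}]$.

Consider the restriction of the $J$-function to $x$,
\[
J_x=1+\sum_{d\neq0}q^d\Big\langle\frac{[x]}{\hbar(\hbar-\psi)}\Big\rangle_{0,1,d},
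\]
with coefficients expanded at $\hbar=0$. By Givental \cite{Gi}, $\log J_x$ has at most a simple pole there, and its residue $u_x\in\C(\ft)[[q]]$ satisfies
\begin{equation}\label{e:ux}
\ev_x(c_1^T(\mathcal A_i))=\mathcal A_i|_x+q_i\partial_{q_i}u_x .
\end{equation}
Here $\mathcal A_i|_x$ is the weight of the fiber at $x$.

For $\lambda$ in the coroot lattice, let $S_\lambda\in\sR$ be the equivariant Seidel element. It is a homogeneous unit, and it is multiplicative in $\lambda$. Put $\mathcal G_x^\lambda=\prod_ww^{\pair w\lambda}$, the product being over the weights of $T_xX$. The limit $\hbar\to0$ of Iritani's formula for shift operators \cite[Theorem 3.14]{Ir} reads
\begin{equation}\label{e:Sx}
\ev_x(S_\lambda)=\prod_iq_i^{-\pair{\mathcal A_i|_x}\lambda}\cdot\mathcal G_x^\lambda\cdot e^{-\partial_\lambda u_x}.
\end{equation}
It follows that every local holomorphic family $\varphi$ of characters of $\sR$ satisfies
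\begin{equation}\label{e:lag}
q_i\partial_{q_i}\log\varphi(S_\lambda)=-\partial_\lambda\varphi(c_1^T(\mathcal A_i)).
\end{equation}
Finally, for every root $\alpha$,
\begin{equation}\label{e:cong}
S_{\alpha^\vee}-1\in\alpha\,\sR .
\end{equation}
This holds because the $SL_2$-bundle $\mathcal O(1)\oplus\mathcal O(-1)$ deforms to the trivial bundle, equivariantly for $\ker\alpha$. It is a special case of the action of the homology of the affine Grassmannian on $\sR$, see \cite{Te,GMP}.

\subsection{Critical points of the superpotentials}
Let $P$ be admissible. By the quantum K\"unneth formula, the algebra $\sR\otimes_\sA(QH_T^*(G/P)\otimes\sk)$ is $H_T^*(Y)\otimes\sk$ with a quantum product. Let $\mathsf I_P$ be the ideal generated by the elements
\[
[\tD]-n_Dz_D\qquad(D\in\D_P),
\]
and let $\sH_P$ be the quotient. We prove the following in Section~\ref{s:floer}.

\begin{prop}\label{p:floer}
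The term of highest cohomological degree of any element of $\mathsf I_P$ restricts to zero on $Y^\circ$.
\end{prop}

By \eqref{e:der} and \eqref{e:J},
\begin{equation}\label{e:H}
\sH_P=(\sR\otimes_\sA\sJ_P)\big/\big(c_1^T(\mathcal A_i)-q_i\partial_{q_i}\widetilde\F_P\big).
\end{equation}
In particular $\sH_P$ is a finite $\sJ_P$-algebra. By \eqref{e:c1} and \eqref{e:der}, we have
\begin{equation}\label{e:c1F}
c_1^T(X)=\F_P\quad\text{in }\sH_P.
\end{equation}

\begin{lemma}\label{l:rank}
The rank of $\sH_P$ over $\sJ_P$ is at least $r_P$.
\end{lemma}

\begin{proof}
We have $H_T^*(Y^\circ)=\C[\ft]\otimes_{\C[\ft]^W}\C[\ft_H]^{W_H}$. This ring is generated by Chern classes of equivariant bundles, and these bundles extend to $Y$ as coherent sheaves. So restriction from $Y$ is onto. By Proposition~\ref{p:floer}, $\gr\sH_P$ surjects onto $H_T^*(Y^\circ)\otimes\sk$, which has rank $[W_L:W_H]$ over $\gr\sJ_P$ by \eqref{e:gr}. Now compare the leading terms of the Hilbert polynomials of $\sH_P$ and $\sJ_P$ over the fraction field of $\sk$.
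\end{proof}

Let $(a,q)$ be general, and let $y=(b,z)$ be a critical point of $\widetilde\F_P$ over it. Let $\Sigma(y)$ be the fiber of $\operatorname{Spec}\sH_P$ over $y$. By \eqref{e:H}, it is the set of characters of the semisimple algebra $\sR_{a,q}$ that take prescribed values on $H^2_T(X)$. Its cardinality is the rank in Lemma~\ref{l:rank}.

\begin{lemma}\label{l:disj}
The sets $\Sigma(y)$ are pairwise disjoint as $P$ and $y$ vary.
\end{lemma}

\begin{proof}
We first show that $\varphi(S_\lambda)\,p(b)^\lambda=1$ for $\varphi\in\Sigma(y)$. Since $\sJ_P$ is a domain, it is enough to do so near the \'etale point of Theorem~\ref{t:B}. There $y$ is a holomorphic function of $(a,q)$.

The critical value $\widetilde\F_P(y)$ has derivative $\log p^\lambda$ in the direction $\lambda$, and derivative $\varphi(c_1^T(\mathcal A_i))$ in the direction $q_i\partial_{q_i}$. Comparing with \eqref{e:lag}, we see that $\varphi(S_\lambda)p^\lambda$ is locally independent of $q$. It is also homogeneous of degree zero, since $\deg S_\lambda=0$ by \eqref{e:cong}.

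The symmetric functions of these numbers, for $\varphi\in\Sigma(y)$, are bounded near the \'etale point, hence holomorphic there. Being independent of $q$ and of degree zero, they are constant. At $a=0$ we have $S_\lambda=1$ and $p=1$, which proves the assertion.

Thus $\varphi$ determines $p(b)$, and hence $b$. The Bruhat decomposition of $b$ determines $P$ and $t$. The relation $[\tD]=n_Dz_D$ then determines $z_D$ whenever $m_D=1$. Together with $q$, these functions generate $\sk$. So $\varphi$ determines $y$.
\end{proof}

\subsection{Image of the first Chern class}
Choose $\mathcal A=\bigotimes\mathcal A_i^{k_i}$ with all $k_i>0$, and put $\mu(x)=\mathcal A|_x$. We take the $k_i$ general, so that a coroot kills $\mu(x)$ only if it kills every $\mathcal A_i|_x$. We prove the following in Section~\ref{s:comp}.

\begin{prop}\label{p:comp}
There is an injection $\Phi$ from the set of blocks to the set of admissible parabolic subgroups. Each block $\mathcal C$ contains a point $x$ such that exactly $r_{\Phi(\mathcal C)}$ fixed points have weight $\mu(x)$.
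\end{prop}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:comp}]
For each admissible $P$, the union of the sets $\Sigma(y)$ is nonempty by Theorem~\ref{t:B} and Lemma~\ref{l:rank}. It is stable under monodromy and under $W$, so it corresponds to a union of blocks. These unions are disjoint for different $P$, by Lemma~\ref{l:disj}. By Proposition~\ref{p:comp} there are at most as many blocks as admissible subgroups. Hence each $P$ gives a single block $\mathcal C_P$, every block arises in this way, and $\Phi$ is bijective. This proves Theorem~\ref{t:comp}.

Characters $\ev_x$ that agree on $H^2_T(X)$ have the same weight $\mu(x)$. Therefore
\[
r_P\le\operatorname{rk}_{\sJ_P}\sH_P\le r_{\Phi(\mathcal C_P)}.
\]
The map $P\mapsto\Phi(\mathcal C_P)$ is a permutation, so summing over $P$ shows that equality holds throughout.

The domain $\sJ_P$ injects into $\sH_P$, and it contains the image of $\sR^{\rm div}$ by \eqref{e:H}. This defines $\Theta$, and \eqref{e:c1F} gives its value on $c_1^T(X)$. For general $(a,q)$, the sets $\Sigma(y)$ are exactly the fibers of $\operatorname{Spec}\sR\to\operatorname{Spec}\sR^{\rm div}$. So $\Theta$ is generically an isomorphism, and the ranks are as stated. It is injective because $\sR$ is torsion-free over $\sA$.
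\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Formula \eqref{e:char} follows from the theorem, and its left-hand side has coefficients in $\sA$. Any critical point defines a character of $\sR^{\rm div}$ through $\Theta$. This character extends to the finite extension $\sR$, so the critical value is an eigenvalue.
\end{proof}

\section{Proof of Proposition~\ref{p:floer} and holomorphic discs}\label{s:floer}

\subsection{A homogeneous Lagrangian}
Fix a maximal compact subgroup $K\subset G$ such that $K\cap T$ is maximal compact in $T$. Fix a $K$-invariant metric of positive curvature on $K_Y^{-1}$. Then $-\log|s|$ is a proper K\"ahler potential on $Y^\circ$. By Kempf--Ness theory, its critical set is a single orbit $C=Ky_0$, on which the moment map vanishes, and $G_{y_0}$ is the complexification of $K_{y_0}$. Moving $y_0$ by $K$, we may assume that it lies over $eP$ and that $H=G_{y_0}$ is as in Definition~\ref{d:adm}.

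Thus $C=K/K_H$ is Lagrangian, and it is a deformation retract of $Y^\circ$. A class $\beta\in\pi_2(Y,C)$ has Maslov index $2\sum m_D\tD\cdot\beta$, and its area is proportional to this number. So $C$ is monotone, and nonconstant holomorphic discs have index at least two. A disc of index two meets a single $\tD$, once and transversally, and $m_D=1$.

The group $\pi_2(Y,C)=\pi_2(X,X_P)$ is the fundamental group of the preimage of $X_P$ in the universal torsor of $X$, because that torsor is $2$-connected. The preimage contains a dense orbit of a connected solvable group, so this group is abelian. Hence $\pi_2(Y,C)=H_2(Y,Y^\circ)=\Z^{\D_P}$, through the intersection numbers $\tD\cdot\beta$.

\begin{lemma}\label{l:discs}
Let $m_D=1$. There are exactly $n_D$ holomorphic discs $u$ of index two with $u(0)\in\tD$ and $u(1)=y_0$. Each has the form $\zeta^\xi y_0$, where $i\xi\in\fk$ centralizes $H^\circ$. If $i\xi,\xi_2,\dots,\xi_n$ is a basis of $\fk$ modulo $\fk_H$, then $\partial_\zeta u,\xi_2u,\dots,\xi_nu$ is a frame of $u^*TY$. In particular these discs are regular.
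\end{lemma}

\begin{proof}
Translate the curve of Lemma~\ref{l:nu} by $G$ so that it has the form $\zeta^{\xi_0}y_0$. Then $G_\nu$ is an open subgroup of $H$, so its connected centralizer is the complexification of a subgroup of $K$. By the Iwasawa decomposition, this centralizer contains an element $g$ such that $\xi=\operatorname{Ad}_g\xi_0$ lies in $i\fk$ and $\zeta^{\xi_0}g^{-1}\zeta^{-\xi_0}$ is bounded near $0$. The last expression is single-valued because $e^{2\pi i\xi_0}\in G_\nu$. Therefore
\[
u(\zeta)=\zeta^\xi y_0=g\,(\zeta^{\xi_0}g^{-1}\zeta^{-\xi_0})\,\zeta^{\xi_0}y_0
\]
is a disc with boundary on $C$ that meets the open orbit of $\tD$ transversally. Along $u$, the algebra $\fg$ spans the logarithmic tangent bundle and $H^\circ$ acts trivially. This gives the frame. The pointwise stabilizer of $u$ in $K$ contains $K\cap G_\nu$ and fixes a general normal vector, so it equals $K\cap G_\nu$. It has index $n_D$ in $K_H$.

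It remains to show that any other such disc $u_1$ is a $K$-translate of $u$. The image of $\fg$ in $u_1^*TY$ is a subsheaf of some colength $l\ge1$. With the boundary condition $TC$ it has Maslov index $2-2l$. It is generated by real sections, so this index is nonnegative and $l=1$. Hence the normal vector of $u_1$ also lies in the open orbit. The implicit function theorem now gives a holomorphic germ $g(\zeta)$ with $u_1=gu$ near $0$.

For $\zeta\neq0$, the solutions of $gu(\zeta)=u_1(\zeta)$ in $G/H^\circ$ form a finite covering of the punctured disc. So the germ continues to a holomorphic disc in $G/H^\circ$ with boundary on $K/K_H^\circ$. Its image in $Y^\circ$ has area zero. The disc is therefore constant, and $u_1\in Ku$.
\end{proof}

\subsection{Orientations}
The manifold $C$ need not be orientable, so we use Zapolsky's canonical orientations \cite{Za}. These require that $w_2(TC)$ vanish on spheres in $C$ that are contractible in $Y$. Each class $\beta$ then defines a rank one local system $\fo_\beta$ on $C$, with holonomy in $\{\pm1\}$. Its fiber at $y$ is the complexified orientation line of the Cauchy--Riemann operators of discs of class $\beta$ based at $y$. Gluing defines associative products $\fo_\beta\otimes\fo_{\beta'}\to\fo_{\beta+\beta'}$. A spherical class has a complex orientation, and a regular disc of index two through $y$ defines a generator of the fiber at $y$.

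\begin{lemma}\label{l:or}
The condition on $w_2$ holds. There are flat generators $z^\beta$ of $\fo_\beta$, for $\beta\in\Gamma_P$, such that $z^\beta z^{\beta'}=z^{\beta+\beta'}$ and the following hold.
\begin{enumerate}
\item The complex orientation of $d\in H_2(Y,\Z)$ is $(-1)^{\pair{2\rho_H}{d'}}z^d$, where $d'$ is the projection of $d$ to $G/P$.
\item Each disc in Lemma~\ref{l:discs} defines the generator $z_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A3) there is a character $\eta$ of $P$ congruent to $2\rho_H$ modulo $2$. Let $K_2=K_H^\circ(K\cap T)$, and let $\mathcal K=K\times_{K_2}\fk_H$, a bundle on $K/K_2$. The representation $\fk_H\oplus\C_{-\eta}$ of the connected group $K_2$ lifts to the spin group. So $\mathcal K\oplus\LL_\eta$ has an equivariant spin structure.

On the finite cover $\widetilde C=K/(K_H\cap K_2)$ of $C$, the bundle $T\widetilde C\oplus\mathcal K$ is the trivial bundle $\fk$. We obtain a relative spin structure on $\widetilde C$ with background class $w_2(\LL_\eta)$, and the condition on $w_2$ follows. Concretely, suppose that the boundary of a disc lifts to $\widetilde C$. Trivializing $\LL_\eta$ over the disc gives a stable framing of $\mathcal K$, and hence of $TC$, along the boundary. These framings define orientations $z^\beta$ that are multiplicative and satisfy (1), see \cite[Chapter 8]{FOOO}.

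Let $u=\zeta^\xi y_0$ be as in Lemma~\ref{l:discs}. Its projection to $G/P$ lies in the component $F_0$ of the fixed locus of $K_H^\circ$ through $eP$. This component is an orbit of the connected centralizer of $K_H^\circ$ in $K$. An element of $L$ that centralizes $H^\circ\supset T_L$ lies in $T$. So $e^{2\pi i\xi}\in K_2$, and the boundary of $u$ lifts to $\widetilde C$. For the same reason $F_0$ lifts to $K/K_2$, and on this lift $\mathcal K$ is the constant subbundle $\fk_H\subset\fk$.

The image of the boundary in $K/K_2$ therefore bounds a disc over which the constant frame of $\mathcal K$ and the chosen frame of $\LL_\eta$ both extend. So the framing of $TC$ is the one given by $i\xi,\xi_2,\dots,\xi_n$. By Lemma~\ref{l:discs}, the framed boundary problem is that of the disc $(\zeta,1,\dots,1)$ on $(S^1)^n\subset\C^n$ with its standard framing. That disc counts positively \cite{Cho}, which proves (2).

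Finally, $\Gamma_P$ is generated by the classes in (1) and (2). For these, $z^\beta$ has just been described without reference to a lift to $\widetilde C$. So all the $z^\beta$ descend to $C$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:floer}}
We pass to a finite-dimensional Borel construction, so that only closed monotone Lagrangians occur. Let $\mathbb B=(\PP^N)^{\dim T}$, and let $C_N\subset Y_N$ be the associated bundles over $\mathbb B$. For large $N$, the manifold $Y_N$ is the symplectic reduction of $Y\times(\C^{N+1})^{\dim T}$ at the monotone level. Since the moment map vanishes on $C$, the reduced form restricts on $C_N$ to the pullback of the monotone form on $\mathbb B$. Hence
\[
C_N\subset M:=Y_N\times\overline{\mathbb B}
\]
is Lagrangian. The group $\pi_2(M,C_N)$ is generated by $\pi_2(Y,C)$ and by spherical classes. So it is abelian, and $C_N$ is monotone. Lemma~\ref{l:or} carries over to $C_N$, because its construction is equivariant.

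A holomorphic sphere or disc with nonconstant projection to $\mathbb B\times\overline{\mathbb B}$ has index at least $N-c$, with $c$ independent of $N$. For spheres this holds because the reduction is already K\"ahler at a level independent of $N$. For discs it follows from positivity of intersection with the $\tD$. Consequently, in any fixed range of degrees and for large $N$, the map $QH_T^*(Y)\to QH^*(M)$ is multiplicative. Also, the discs of index two are those of Lemma~\ref{l:discs}, and they remain regular. No sphere of Chern number one meets $C_N$, since rational curves meeting $Y^\circ$ are free. So the count of discs of index two is unchanged by a small perturbation of the complex structure.

We use the pearl complex of $C_N$ \cite{BC,Za}, with almost complex structures close to the given one. In those references, the hypothesis on the minimal Maslov number serves to exclude nonconstant discs of index less than two. Here such discs are excluded by Gromov compactness. We need three standard properties.
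\begin{enumerate}
\item[(F1)] The complex is the Morse complex of $C_N$ with coefficients in $\bigoplus_\beta\fo_\beta$. Its differential is $\sum_{l\ge0}d_l$, where $d_0$ is the Morse differential and $d_l$ changes the Morse index by $1-l$. The ring $\sk$ acts through the sections $z^\beta$.
\item[(F2)] The ring $QH^*(M)$ acts up to homotopy, and spherical classes act by their complex orientations. A class of degree $k$ raises the Morse index by at most $k$, and the top term is cup product with its restriction to $C_N$. The homotopies obey the corresponding bound, since they count curves of nonnegative index.
\item[(F3)] A divisor disjoint from $C_N$ sends the unit to a multiple of the unit. The coefficient is the count of discs of index two through a point, weighted by their intersection numbers with the divisor \cite{Au,Sm}.
\end{enumerate}
By Lemmas~\ref{l:discs} and~\ref{l:or}, the Novikov variables act as in \eqref{e:mon} and \eqref{e:twist}, and $[\tD]*1=n_Dz_D\cdot1$.

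By homological perturbation we may replace the complex by $\bigoplus_\beta H^*(C_N;\fo_\beta)$, with $d_0=0$. We claim that for large $N$ the differential vanishes in Morse degrees at most $2N$.

Put $\mathsf S=H^*_{H^\circ}(\mathrm{pt})$. The holonomy of $\fo_\beta$ is a character $\epsilon$ of $\pi_1(C_N)=\pi_0(H)$. In our range of degrees,
\[
H^*(C_N;\fo_\beta)=\C[\ft]\otimes_{\C[\ft]^W}\mathsf S_\epsilon,
\]
where $\mathsf S_\epsilon$ is the isotypic part. By (F2), the first $d_l$ that is nonzero in this range commutes with $H_T^*(Y)$, hence with its quotient $H_T^*(Y^\circ)$. There are finitely many of these modules, and they are finitely presented. So for large $N$ we would get a nonzero $\mathsf S^{\pi_0(H)}$-linear map $\mathsf S_\epsilon\to\mathsf S_{\epsilon'}$ of negative degree.

Such a map is multiplication by a rational function on $\operatorname{Spec}\mathsf S=\ft_H/W_{H^\circ}$. By (A2), the group $W_H/W_{H^\circ}$ acts on this space freely in codimension one. The common zeros of $\mathsf S_\epsilon$ therefore have codimension at least two, so the rational function is a polynomial. It cannot have negative degree, and the claim follows.

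Now let $g=\sum_Dg_D\star([\tD]-n_Dz_D)$, and take $N$ large compared with the degrees of the $g_D$. By (F2) and (F3), $g*1$ is the boundary of a chain of Morse degree at most $2N$. By the claim, $g*1=0$. The component of $g*1$ in the top degree of $g$ is the restriction of the highest term of $g$ to $C_N$. This restriction therefore vanishes. \qed

\section{Proof of Proposition~\ref{p:comp} and torus fixed points}\label{s:comp}

We substitute $q^d=\varepsilon^{\mathcal A\cdot d}$ in the series $\ev_x$. By \eqref{e:Sx},
\begin{equation}\label{e:lead}
\ev_x(S_\lambda)=\varepsilon^{-\pair{\mu(x)}\lambda}\,\mathcal G_x^\lambda\,(1+O(\varepsilon)).
\end{equation}

\subsection{Fixed curves and surfaces}
Let $Z$ be a positive-dimensional component of the fixed locus of $(\ker w)^\circ$. We call the source and the sink of the residual action on $Z$ its \emph{ends}.

\begin{lemma}\label{l:wall}
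Let $\mathcal C$ be a block and $x\in\mathcal C\cap Z$. Suppose that $\mathcal C$ does not contain both ends of $Z$. Then $w$ is proportional to a root $\alpha$, we have $Z\cong\PP^1\times\PP^1$, the point $x$ is off the diagonal, and
\begin{equation}\label{e:wall}
\pair{\mu(x)}{\alpha^\vee}=0,\qquad\mathcal G_x^{\alpha^\vee}\big|_{\alpha=0}=1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal O_w$ be the local ring of $\C[\ft]$ at $(w)$. By localization and Hensel's lemma, $Z$ defines an idempotent of $QH_T^*(X)$ over the regular ring $\mathcal O_w[[q]]$. The block $\mathcal C$ defines an idempotent over the fraction field of this ring. Their product corresponds to $\mathcal C\cap Z$. By normality, for every $\gamma\in\sR$,
\begin{equation}\label{e:norm}
\prod_{x'\in\mathcal C\cap Z}\ev_{x'}(\gamma)\in\mathcal O_w((\varepsilon)).
\end{equation}
If $Z$ is a surface, then $\mathcal C\cap Z$ is stable under $s_\alpha$, which exchanges the ends. By Theorem~\ref{t:brion}, two cases remain.

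\emph{Case 1: $Z\cong\PP^k$ with $k\in\{1,2\}$, and $\mathcal C\cap Z=\{x\}$.} By \eqref{e:ux} and \eqref{e:norm}, $u_x$ has coefficients in $\mathcal O_w$. Let $\delta$ be the $\mathcal A$-degree of a line in $Z$. We compute $J_x$ up to order $\varepsilon^\delta$ by virtual localization for $(\ker w)^\circ$. The Euler classes of the virtual normal bundles are invertible over $\mathcal O_w$.

If the marked point lies on a component that is moved by this torus, then $\psi$ is invertible over $\mathcal O_w$. If the maximal connected subcurve through the marked point that maps to $Z$ is contracted, then $\psi$ is nilpotent. In both situations the contribution lies in $\mathcal O_w((\hbar))$.

The only other contribution has degree exactly $\delta$, and comes from the space $\PP^{k-1}$ of lines in $Z$ through $x$. It equals $\int e/(\hbar(\hbar-\psi))$, where $e$ is a unit of $H_T^*(\PP^{k-1})\otimes\mathcal O_w$. Write $e=e_0+e_1\psi$, with $e_0\in\mathcal O_w^\times$ and with $e_1=0$ if $k=1$. The residue at $\hbar=0$ is $-e_0\int\psi^{-1}$, and $\int\psi^{-1}$ is a nonzero multiple of $w^{-k}$. So the coefficient of $\varepsilon^\delta$ in $u_x=\operatorname{Res}_{\hbar=0}\log J_x$ has a pole along $w=0$. This case is impossible.

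\emph{Case 2: $Z$ is ruled, and $\mathcal C\cap Z=\{x,s_\alpha x\}$ consists of the two fixed points that are not ends.} By \eqref{e:cong} and \eqref{e:norm}, all coefficients of
\[
\big(\ev_x(S_{\alpha^\vee})-1\big)\big(\ev_{s_\alpha x}(S_{\alpha^\vee})-1\big)
\]
are divisible by $\alpha^2$. Choose the sign of $\alpha$ so that $\pair{\mu(x)}{\alpha^\vee}\ge0$. If this number is positive, then the leading coefficient is $-\mathcal G_x^{\alpha^\vee}$, by \eqref{e:lead}.

For $Z=\mathbb F_n$, the two points lie on the negative section, so the number is positive. The weights of $T_xZ$ are $\alpha$ and $-n\alpha/2$. So $\mathcal G_x^{\alpha^\vee}$ has order $2-n<2$ along $\alpha=0$, a contradiction.

For $Z=\PP^1\times\PP^1$, the weights are $\pm\alpha$ and the order is zero. Hence $\pair{\mu(x)}{\alpha^\vee}=0$. At $\alpha=0$ the constant term is $(\mathcal G-1)(\mathcal G^{-1}-1)$, where $\mathcal G=\mathcal G_x^{\alpha^\vee}|_{\alpha=0}$. So $\mathcal G=1$.
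\end{proof}

\subsection{The extremal point of a block}
Fix a general dominant coweight $\theta$. Given a block $\mathcal C$, choose $x\in\mathcal C$ with $\pair{\mu(x)}\theta$ maximal. Then $\mu(x)$ is dominant. Let $P_M=MU_M\supset B$ be the parabolic subgroup whose Levi subgroup $M$ centralizes $\mu(x)$.

The point $(x,eP_M)$ is fixed by $T$, and has weight zero for the ample bundle $\mathcal A\boxtimes\LL_{\mu(x)}$. It is thus a zero of the moment map, and so it is semistable. This means that for some $k$ there is a $P_M$-eigensection $\sigma$ of $\mathcal A^k$, of weight $k\mu(x)$, with $\sigma(x)\neq0$. Since $X$ is spherical, $\sigma$ is unique up to a scalar. By Theorem~\ref{t:LST},
\begin{equation}\label{e:slice}
\{\sigma\neq0\}\cong U_M\times(M\times^{H_x}V).
\end{equation}
In an affine variety the orbit of a $T$-fixed point is closed, so we may take for $H_x$ the stabilizer of $x$ in $M$. The same argument applies to every fixed point of weight $\mu(x)$. So these points form the orbit $W_Mx\cong W_M/W_x$, where $W_x$ is the stabilizer of $x$ in $W_M$.

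Let $\Psi$ be the set of roots of $M$ that are not roots of $H_x$. The weights of $T_xX$ are the roots of $U_M$, the elements of $\Psi$, and the weights of $V$. Apply Lemma~\ref{l:wall} to the component $Z$ through $x$ defined by one of these weights. If $\mathcal C$ contains both ends of $Z$, then $x$ is the upper end, and all weights of $T_xZ$ are positive on $\theta$. Otherwise the weights of $T_xZ$ are a pair $\pm\alpha\in\Psi$. Since $\Psi=-\Psi$, we conclude:
\begin{enumerate}
\item[(a)] every weight of $V$ is positive on $\theta$, and none is proportional to an element of $\Psi$;
\item[(b)] every $\alpha\in\Psi$ satisfies \eqref{e:wall}, and $s_\alpha\notin W_x$.
\end{enumerate}

\begin{lemma}\label{l:orth}
Every weight $\chi$ of $V$ is orthogonal to every $\alpha\in\Psi$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the plane spanned by $\chi$ and $\alpha$, and let $V_\Pi$ be the sum of the weight spaces of $V$ with weights in $\Pi$. By \eqref{e:wall}, the linear form $\chi|_{\alpha=0}$ has exponent zero in $\mathcal G_x^{\alpha^\vee}|_{\alpha=0}$. The roots of $U_M$ are permuted by $s_\alpha$, and $\Psi=-\Psi$, so these weights contribute nothing to the exponent. Hence the sum $\chi_\Pi$ of the weights of $V_\Pi$ is orthogonal to $\alpha$. We are done if $\dim V_\Pi=1$, so suppose that $\dim V_\Pi\ge2$.

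Let $l$ and $l'$ be the numbers of positive roots of $M$ and of $H_x$ in $\Pi$. Then $l'<l$. By (a) we have $\chi_\Pi\neq0$. As $\chi_\Pi$ is orthogonal to the roots of $H_x$ in $\Pi$, it follows that $l'\le1$.

Consider the locus in $M\times^{H_x}V$ fixed by the common kernel of $\Pi$. Its component through $x$ is spherical by Theorem~\ref{t:brion}, so
\[
2(l-l')+\dim V_\Pi\le l+2 .
\]
This forces $l=2$, $l'=1$ and $\dim V_\Pi=2$, and equality holds. The roots of $M$ in $\Pi$ are $\pm\alpha$ and $\pm\beta$, where $\beta$ is a root of $H_x$ orthogonal to $\alpha$. Because equality holds, the $SL_2$ attached to $\beta$ acts nontrivially on the component, and hence on $V_\Pi$. So the weights of $V_\Pi$ are $\chi$ and $s_\beta\chi$, and $0=\pair{\chi_\Pi}{\alpha^\vee}=2\pair\chi{\alpha^\vee}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:comp}}
Let $M_1$ be the product of the simple factors of $M$ that are not contained in $H_x$, and let $M_2\subset H_x$ be its connected centralizer in $M$. The root spaces of $\Psi$ generate an ideal of $\operatorname{Lie}M$, so the coroots of $\Psi$ span $\operatorname{Lie}(T\cap M_1)$. By Lemma~\ref{l:orth}, the group $(H_x\cap M_1)^\circ$ acts trivially on $V$. In particular $V$ is a spherical $M_2$-module.

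Let $P_2=L_2U_2\subset M_2$ be the stabilizer of the open Borel orbit in $V$, and choose $v$ in this orbit as in Theorem~\ref{t:LST}(1). We define
\[
\Phi(\mathcal C)=P=M_1P_2U_M,\qquad\text{so that }L=M_1L_2 .
\]
The point $[1,v]$ of \eqref{e:slice} has an open $P$-orbit. Its stabilizer is $\{h\in H_x\cap M_1P_2:hv=v\}$, with identity component $(H_x\cap M_1)^\circ(P_2)_v^\circ$. This group is reductive. It is therefore conjugate under $U$ to its image $H$ in $L$.

The group $H$ contains $T_L$, and the roots of $L$ that are not roots of $H$ form the set $\Psi$. An element of $H_x\cap M_1$ commutes with $M_2$, so it preserves the orbit $P_2v$. It follows that
\[
W_H=(W_x\cap W_{M_1})\times W_{L_2},\qquad[W_L:W_H]=[W_M:W_x].
\]
The second equality gives the required count of fixed points of weight $\mu(x)$.

We check that $P$ is admissible. Condition (A2) follows from (b). For $\alpha\in\Psi$, the weights of $U_M$ and of $V$ contribute $1$ to $\mathcal G_x^{\alpha^\vee}|_{\alpha=0}$, while $\Psi$ contributes $(-1)^{\pair\kappa{\alpha^\vee}}$. So $\kappa=2\rho_L-2\rho_H$ is even on the coroots of $\Psi$. It is also even on the coroots of $H$. This proves (A3).

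For (A1), take a $W_H$-invariant rational weight of $T_L$. It is a $W_x$-invariant rational weight of $T\cap M_1$, so a multiple of it extends to a character of $H_x$. This character defines a $P_M$-linearized line bundle on \eqref{e:slice}, which extends to $X$. The extension is a product of powers of the $\mathcal A_i$, twisted by a character of $P_M$. By the choice of $\mathcal A$, its weight at $x$ is killed by all coroots of $M$. So the given weight is zero.

It remains to prove that $\Phi$ is injective. Let $\sigma'$ be a $P$-eigensection of $\mathcal A^{kj}$. The function $\sigma'/\sigma^j$ is regular on \eqref{e:slice}, and its restriction to $V$ is nonzero because $PV$ is dense. By (a), its weight is either zero or negative on $\theta$. Hence $\mu(x)$ is the unique maximum of $\theta$ among the normalized weights of $P$-eigensections of powers of $\mathcal A$. So $P$ determines $\mu(x)$, hence the orbit $W_Mx$, and hence $\mathcal C$. \qed

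\section{Appendix}

We prove Lemma~\ref{l:sign}. By duality for tori, it is enough to show the following. If $\lambda=\sum_{\alpha\in I^P}k_\alpha\alpha^\vee$ is integral, and $\pair{\omega_D}\lambda=0$ for all $D\in\D_P$ with $m_D>1$, then $\pair\kappa\lambda$ is even.

A simple root $\alpha$ \emph{moves} a $B$-stable prime divisor $D$ if $\pair{\omega_D}{\alpha^\vee}>0$. This number is at most $2$. We use three facts from Luna's theory, see \cite[Section 2]{GH}.
\begin{enumerate}
\item[(L1)] If $\alpha$ moves no divisor, then $\alpha^\vee$ vanishes on $\Lambda$.
\item[(L2)] If $\alpha$ moves more than one divisor, then $\alpha\in\Lambda$, and every simple root that moves one of these divisors also moves more than one.
\item[(L3)] If distinct simple roots $\alpha,\beta$ move the same divisor and no other, then $\alpha+\beta\in\Lambda$, and $\alpha^\vee=\beta^\vee$ on $\Lambda$.
\end{enumerate}

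The affine variety $\bar X=L/HZ(L)$ is the quotient of $X_P$ by $UZ(L)$, and its Picard group is finite by (A1). So each $B$-stable prime divisor $E\notin\D_P$ is the zero set in $X_P$ of a regular eigenfunction pulled back from $\bar X$. The weights $\gamma_E$ of these functions are linearly independent and generate the weight cone of $\bar X$.

Let $\varpi_\beta\in\mathbb QI_P$ be the fundamental weights of $[L,L]$, and let $*$ be its opposition involution. Up to a finite cover, $\bar X$ is a product of quotients of simple groups by connected spherical subgroups of full rank. By Kr\"amer's table \cite{Kr}, its weight cone is generated by the weights $\varpi_\beta+\varpi_{\beta^*}$, for $\beta$ outside a $*$-stable subset $I_0\subset I_P$. Up to scalars, these are therefore the $\gamma_E$. It follows that a root in $I_P\setminus I_0$ moves exactly one divisor, and a root in $I_0$ moves none.

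\emph{Step 1: $\pair{\gamma_E}\lambda=0$.} Suppose that $m_D=1$. The map $X_P\to L/N_L(\operatorname{Lie}H)$ sends a point to the image in $\operatorname{Lie}L$ of its isotropy algebra. By Lemma~\ref{l:nu} it extends equivariantly to a general point of $D$. Since $\bar X$ is finite over the target, $v_D(\gamma_E)=0$.

By the assumption on $\lambda$, we get $\pair{\gamma_E}\lambda=v_E(\gamma_E)\pair{\omega_E}\lambda$. The divisor $E$ is moved by some $\beta\in I_P$. If it were also moved by some $\alpha\in I^P$, then (L2) and (L3) would give $\pair{\gamma_E}{\alpha^\vee}=\pair{\gamma_E}{\beta^\vee}>0$. This is impossible, because $\gamma_E$ is a nonnegative combination of $I_P$. So $\pair{\omega_E}\lambda=0$.

\emph{Step 2: $\pair\beta\lambda=0$ for $\beta\in I_0$.} Let $\alpha\in I^P$ be adjacent to $\beta$. We have
\[
\sum_{D\in\D_P}m_D\pair{\omega_D}{\alpha^\vee}=\pair{2\rho_P}{\alpha^\vee}\ge3 .
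\]
By (L1) applied to $\beta$, the lattice $\Lambda$ contains neither $\alpha$ nor $\alpha+\alpha'$, for any simple root $\alpha'\neq\beta$. So $\alpha$ moves exactly one divisor $D$, and no other simple root moves $D$. The displayed inequality gives $m_D>1$, and therefore $k_\alpha=0$.

Let $\bar\lambda$ be the image of $\lambda$ in the coweight lattice of $L/Z(L)$. By Step 1, $\bar\lambda+\bar\lambda^*$ lies in the span of the coroots of $I_0$. By Step 2 it is orthogonal to $I_0$. Hence $\bar\lambda^*=-\bar\lambda$. Since $*$ permutes the fundamental coweights, we can write $\bar\lambda=\lambda_1-\lambda_1^*=\lambda_1+w_L\lambda_1$ for a coweight $\lambda_1$, where $w_L$ is the longest element of $W_L$. So $\bar\lambda$ is congruent to $2\lambda_1$ modulo coroots. By (A3), $\pair\kappa\lambda$ is even. \qed

\end{document}
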